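\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cH}{\mathcal H}
\newcommand{\KK}{\mathscr K_\Lambda}
\newcommand{\EE}{\mathscr E}
\newcommand{\FB}{\Gamma_\varphi(u)}
\newcommand{\T}{\mathsf T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\d}{\,{\rm d}}

\title[The free boundary for anisotropic stable operators]
{The size of the free boundary in the obstacle problem for anisotropic stable operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
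We study the whole free boundary in the obstacle problem for symmetric stable operators in $\R^n$, for which no frequency function is available. For a dense class of anisotropic kernels, and for all analytic or quasi-analytic obstacles, we prove that
\begin{itemize}
\item[(i)] the order of contact is finite at every free boundary point;
\item[(ii)] the free boundary has Hausdorff dimension at most $n-\gamma$, with $\gamma>0$ independent of the obstacle;
\item[(iii)] $\gamma$ tends to the optimal value $1$ as the anisotropy vanishes.
\end{itemize}
Quasi-analyticity cannot be weakened. We also construct a kernel in this class and a solution, with an obstacle analytic near the free boundary, which has at one point a continuum of blow-ups, none of them homogeneous.
\end{abstract}
\maketitle

\section{Introduction}

Optimal stopping of jump processes and equilibria of interacting particles lead to obstacle problems for nonlocal operators, and in these models there is no reason for the jumps or the interactions to be isotropic. In this paper we consider, for $n\ge2$ and $s\in(0,1)$, the stable operators
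\[
Lv(x):=\mathrm{P.V.}\int_{\R^n}\big(v(x)-v(x+z)\big)K(z)\d z,\qquad K(z):=\frac{a(z/|z|)}{|z|^{n+2s}},
\]
where $a$ is even and positive. A constant $a$ gives a multiple of $(-\Delta)^s$. Given a bounded obstacle $\varphi:\R^n\to\R$, smooth in an open set $\Omega$, we look at bounded solutions, continuous in $\Omega$, of
\begin{equation}\label{e:ob}
\min\{Lu,\;u-\varphi\}=0\quad\text{in }\Omega .
\end{equation}
The choice $\Omega=\R^n$ is the global problem. The free boundary $\FB$ is the boundary in $\Omega$ of $\{u=\varphi\}$. What is known about it depends strongly on the operator.
\begin{itemize}
\item[(i)] \emph{The fractional Laplacian.} The extension of Caffarelli and Silvestre \cite{CS} makes Almgren's frequency available \cite{CSS}. With this tool Focardi and Spadaro \cite{FS18,FS19} proved that, for analytic obstacles, $\FB$ is $(n-1)$-rectifiable with finite Minkowski content. For smooth obstacles they proved rectifiability of the set of points of finite order. Finer results are in \cite{BFR,GR,FrSe,F26}.
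\item[(ii)] \emph{Anisotropic operators.} The optimal regularity of $u$, and the smoothness of $\FB$ near regular points, are due to \cite{CRS,AR,FRS}. The remaining points are much less understood, see \cite{FRbook}. To our knowledge it was not known, for general analytic obstacles, whether $\FB$ has zero Lebesgue measure, nor whether blow-ups are homogeneous.
\end{itemize}

We answer both questions for the following kernels. Write $a=\sum_\ell a_\ell$, with $a_\ell$ a spherical harmonic of degree $\ell$, and set
\[
\KK:=\Big\{a\text{ even}:\ a\ge\Lambda^{-1},\ \ \sum_\ell 9^\ell\|a_\ell\|_{L^\infty(S^{n-1})}\le\Lambda\Big\},\qquad \Lambda\ge1 .
\]
Every positive even polynomial belongs to some $\KK$, so these classes are dense and contain kernels far from the isotropic one.

We say that $\varphi$ is \emph{quasi-analytic} in $\Omega$ if on each compact subset $|\nabla^k\varphi|\le C^{k+1}k!\,M_k$ for all $k$, where $(M_k)$ is log-convex, $1=M_0\le M_1$, and
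\begin{equation}\label{e:DC}
\sum_{k\ge1}\frac1{k\,M_k^{1/k}}=\infty .
\end{equation}
Analytic functions correspond to $M_k\equiv1$. The order of contact is measured by
\[
S(x,r):=r^{-n}\int_{B_r(x)}\big(\mu+r^{-2s}w\big),\qquad w:=u-\varphi,\quad \mu:=Lu .
\]

\begin{theorem}\label{t:main}
Let $a\in\KK$ and let $u$ solve \eqref{e:ob} with $\varphi$ quasi-analytic in $\Omega$. Then
\begin{itemize}
\item[(i)] for every $x\in\FB$ there are $\nu,c>0$ such that $S(x,r)\ge cr^\nu$ for all small $r$;
\item[(ii)] every point of $\FB$ has a neighbourhood in which $\FB$ is porous, hence of upper Minkowski dimension less than $n$;
\item[(iii)] $\dim_\cH\FB\le n-\gamma$, with $\gamma=\gamma(n,s,\Lambda)>0$.
\end{itemize}
\end{theorem}

The bound approaches the optimal value $n-1$ in two regimes.

\begin{theorem}\label{t:sharp}
In the setting of Theorem~\ref{t:main} the following hold.
\begin{itemize}
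\item[(i)] For $\kappa\ge2$, the set of points $x\in\FB$ with $S(x,r)=O(r^\kappa)$ has Hausdorff dimension at most $n-1+C/\log\kappa$, where $C=C(n,s,\Lambda)$.
\item[(ii)] For every $\eps>0$ there is $\delta=\delta(n,s,\Lambda,\eps)>0$ such that $\dim_\cH\FB\le n-1+\eps$ whenever $\|a-1\|_{L^\infty}\le\delta$.
\end{itemize}
\end{theorem}

Condition \eqref{e:DC} is necessary. If it fails, any compact set with empty interior is the zero set, in a ball, of a function $w\ge0$ of the class, and $u=0$ solves \eqref{e:ob} with $\varphi=-w$ (cf.~\cite{FR21}). So the exact threshold for the obstacle is quasi-analyticity rather than analyticity. This gives new information for the fractional Laplacian as well.

\begin{corollary}\label{c:iso}
Let $u$ solve the fractional obstacle problem of \cite{FS19} with a smooth obstacle which is quasi-analytic near the contact set. Then the whole free boundary is $(n-1)$-rectifiable, and outside a set of dimension at most $n-2$ the frequency belongs to $\{2m,\,2m-1+s,\,2m+2s\}_{m\ge1}$.
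\end{corollary}

Our last result shows that the lack of a frequency function is not a technical matter.

\begin{theorem}\label{t:example}
Let $n=2$, $s\in(0,1)$, $h\in\N$ and $\eps>0$. There are a positive even trigonometric polynomial $a$ with $\|a-1\|_{C^h}\le\eps$, numbers $\rho\in(0,1)$ and $\kappa>0$, and a solution $u$ of \eqref{e:ob} in $\R^2$ with these properties.
\begin{itemize}
\item[(i)] $\varphi$ is smooth, vanishes at infinity, and is analytic in a ball containing $\FB$.
\item[(ii)] $w(\rho x)=\rho^\kappa w(x)$ in $B_1$, and infinitely many connected components of $\{w>0\}$ accumulate at $0\in\FB$.
\item[(iii)] $w$ has a continuum of distinct blow-ups at $0$, and none of them is homogeneous.
\end{itemize}
\end{theorem}

Hence there is no monotone, scale invariant quantity for these operators whose constancy forces homogeneity. We stress what is not proved here: for nonconstant $a$ we obtain neither the exact bound $n-1$ nor rectifiability, and we do not cover all analytic kernels.

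The proofs use the signs $w\ge0$ and $\mu\ge0$ in place of monotonicity. For suitable large $\nu$ the function $L|x|^{-n-\nu}$ is negative, because its angular part is asymptotically a negative multiple of the symbol of $L$. Testing the equation with $|x|^{-n-\nu}$ thus produces two terms of the same sign. For $a\equiv1$ these exponents correspond to the frequency gaps of Franceschini and Savin \cite{FrSa}, who also test with special homogeneous functions. The passage to quasi-analytic obstacles follows the classical scheme of Bang \cite{Bang}, and Proposition~\ref{p:high} is modelled on Logunov's simplex lemma \cite{Log}. Related qualitative unique continuation results for nonlocal operators are in \cite{Liess,CGR}.

\section{Preliminaries}\label{s:prel}

Up to Section~\ref{s:proof} we assume $a\in\KK$. Constants $c,C$ depend only on $n,s,\Lambda$ unless otherwise stated.

\subsection{Regularity and localization}
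On a fixed complex neighbourhood of the sphere $|a_\ell|\le2^\ell\|a_\ell\|_{L^\infty}$. Therefore
\begin{equation}\label{e:K}
|\nabla^kK(z)|\le C^{k+1}k!\,|z|^{-n-2s-k}.
\end{equation}
The symbol of $L$ is $|\xi|^{2s}p(\xi/|\xi|)$, where $p(\omega)=c_s\int_{S^{n-1}}|\omega\cdot\theta|^{2s}a(\theta)\d\theta\ge c$. By the Funk--Hecke formula $p=\sum p_\ell$, with $\ell$ even and $\|p_\ell\|_{L^\infty}\le C\|a_\ell\|_{L^\infty}$. The fundamental solution $E$ of $L$ is homogeneous of degree $2s-n$ and analytic off the origin \cite[Section~8.4]{Hor}.

For every $k$ there is an even cutoff $\eta_k$, equal to $1$ on $B_{1/2}$ and supported in $B_1$, with $|\nabla^i\eta_k|\le(Ck)^i$ for $i\le k$ \cite[Section~1.4]{Hor}. Split $K=\eta_kK+(1-\eta_k)K$, after a dilation. Putting $k$ derivatives on $\varphi$ in the first term and on the kernel in the second, we get locally in $\Omega$
\begin{equation}\label{e:Lphi}
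|\nabla^kL\varphi|\le A^{k+1}k!\,M_{k+2},
\end{equation}
with $A$ depending on $\varphi$. The same splitting shows that, for $g$ bounded and integrable, $E*g$ is analytic wherever $g$ is.

We use the optimal regularity theorem \cite{CRS,FRS,RTW}: a solution of \eqref{e:ob} in $B_2$ satisfies $\|u\|_{C^{1+s}(B_1)}\le C(\|u\|_{L^\infty(\R^n)}+\|\varphi\|_{C^3(B_2)})$. It has the following consequence. If $v\ge0$ is bounded with compact support and $\min\{Lv-G,v\}=0$ in $B_2$, then for some $\alpha=\alpha(s)>0$
\begin{equation}\label{e:reg}
\|v\|_{C^{1+s}(B_1)}+\|Lv\|_{C^\alpha(B_1)}\le C\big(\|v\|_{L^1(\R^n)}+\|G\|_{C^3(B_2)}\big).
\end{equation}
Indeed $Lv\le|G|$, so $v$ is locally bounded by the right hand side. One then cuts off $v$ and $G$, and takes $-E*G$ as the obstacle. In particular $w$ and $\mu$ are continuous in $\Omega$, and both vanish on $\FB$.

Our statements are local, so we may assume $0\in\FB$ and $B_8\subset\Omega$. We multiply $w$ by a cutoff in $C_c^\infty(B_5)$ equal to $1$ on $B_4$, and keep the name $w$. Then $w\ge0$ on $\R^n$ and, by \eqref{e:K} and \eqref{e:Lphi},
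\begin{equation}\label{e:loc}
Lw=\mu+f,\qquad \mu\ge0,\qquad w\mu=0,\qquad |\nabla^kf|\le A^{k+1}k!\,M_{k+2}\qquad\text{in }B_3 .
\end{equation}
From now on $A\ge1$ denotes constants which may depend on the solution, but not on $k$, $r$ or the exponent $\nu$ below.

\subsection{The action of $L$ on radial powers}
For $\Re\zeta>0$ let $h_\zeta$ be the distribution $|x|^{-n-\zeta}$, defined by analytic continuation. If $g$ is bounded and smooth on $\overline B_1$, with homogeneous Taylor terms $g_i$ at $0$, and $N>\Re\zeta$, then
\begin{equation}\label{e:fp}
\langle h_\zeta,g\rangle=\int_{B_1}\Big(g-\sum_{i<N}g_i\Big)|x|^{-n-\zeta}
+\sum_{i<N}\frac1{i-\zeta}\int_{S^{n-1}}g_i+\int_{\R^n\setminus B_1}g\,|x|^{-n-\zeta}.
\end{equation}
The poles are simple and lie at the even integers. Bochner's formula for the Fourier transform of $p_\ell(\xi/|\xi|)|\xi|^{\zeta+2s}$ gives, away from the origin,
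\[
Lh_\zeta=Q(\zeta,x/|x|)\,|x|^{-n-\zeta-2s},\qquad Q(\zeta,\omega)=c(\zeta)\sum_\ell q_\ell(\zeta)\,p_\ell(\omega),
\]
where
\[
c(\zeta)=4^s\,\frac{\sin\pi(\frac\zeta2+s)}{\sin\frac{\pi\zeta}2}\,
\frac{\Gamma(\frac{n+\zeta}2+s)\,\Gamma(1+\frac\zeta2+s)}{\Gamma(\frac{n+\zeta}2)\,\Gamma(1+\frac\zeta2)},
\qquad
q_\ell(\zeta)=\prod_{0\le i<\ell/2}\frac{\zeta+n+2s+2i}{\zeta+2s-2i}.
\]

\begin{lemma}\label{l:Q}
The function $Q(\cdot,\omega)$ is holomorphic in $\{\Re\zeta>0\}$, except for simple poles at the even integers. There is $j_0=j_0(n,s,\Lambda)\ge2$ such that every $\nu$ in $\EE:=\{2j-s:\ j\in\N,\ j\ge j_0\}$ satisfies
\begin{equation}\label{e:sign}
c\,\nu^{2s}\le-Q(\nu,\omega)\le C\nu^{2s}\qquad\forall\,\omega\in S^{n-1}.
\end{equation}
Moreover $|Q(\nu+z,\omega)|\le C\nu^{2s}(1+|z|)^{2s}$ for $z$ in the strip $-\frac s2\le\Re z\le2+\frac s2$, provided $z$ lies on its boundary or $|\Im z|\ge1$.
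\end{lemma}

\begin{proof}
Let $\xi:=\frac\zeta2+s$ have distance at least $d>0$ from $\mathbb Z$. The $i$-th factor of $q_\ell$ is bounded by $1+(\ell+n)/|\xi-i|$. On each side of $\Re\xi$ the distances $|\xi-i|$ are at least $d,1,2,\dots$ Hence
\[
|q_\ell(\zeta)|\le\Big(1+\frac{\ell+n}d\Big)^2\binom{\frac32\ell+n}{\frac12\ell}^2\le C(d)\,(1+\ell)^2\,8^\ell ,
\]
and the series converges uniformly. The poles of $q_\ell$ are simple and are cancelled by zeros of $c$, so the first claim follows from the maximum principle. The last claim follows from Stirling's formula.

For $\nu=2j-s$ the quotient of sines equals $-1$, so $c(\nu)=-(1+o(1))\nu^{2s}$ as $j\to\infty$. Also $q_\ell(\nu)\to1$ for each $\ell$, whence $\sup_\ell9^{-\ell}|q_\ell(\nu)-1|\to0$. Thus $-\nu^{-2s}Q(\nu,\cdot)\to p$, uniformly on the sphere and in $a\in\KK$. This proves \eqref{e:sign}.
\end{proof}

\section{Finite order of contact}

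\subsection{A weighted estimate}
For $x\in B_1$, $\nu\in\EE$ and $0\le r\le1$ we set
\[
J_\nu(x,r):=\int_{B_1(x)\setminus B_r(x)}\big(\mu+|y-x|^{-2s}w\big)|y-x|^{-n-\nu}\d y,\qquad J_\nu(x):=J_\nu(x,0).
\]
Directly from the definitions,
\begin{equation}\label{e:SJ}
S(x,R)\le S(x,r)+R^\nu J_\nu(x,r)\qquad\text{for }0<r\le R\le1,
\end{equation}
and $J_\nu(x)<\infty$ implies $S(x,r)=o(r^\nu)$.

Fix $\chi\in C_c^\infty(B_2(x))$ equal to $1$ on $B_{3/2}(x)$, with $0\le\chi\le1$. Testing \eqref{e:loc} with $\chi\psi$, for $\psi\in C^2(\R^n)$ with bounded norm, gives
\begin{equation}\label{e:test}
\int\mu\,\chi\psi-\int w\,L\psi=-\int f\chi\psi-\int w\,L\big((1-\chi)\psi\big).
\end{equation}

\begin{proposition}\label{p:key}
There are $C_1=C_1(n,s,\Lambda)\ge1$ and $A$ such that, for all $x\in B_1$, $\nu=2j-s\in\EE$ and $0<r\le1$,
\begin{equation}\label{e:key}
J_\nu(x,r)\le C_1^\nu\,r^{-\nu}S(x,r)+\beta_\nu,\qquad\beta_\nu:=A^\nu M_{2j+2}.
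\end{equation}
\end{proposition}

\begin{proof}
Translate $x$ to the origin. Choose $\eta\ge0$ of unit integral, supported in $B_{1/2}$, with $|\nabla^i\eta|\le C(C\nu)^i$ for $i\le2j+2$. Let $\eta_r:=r^{-n}\eta(\cdot/r)$ and $\psi:=h_\nu*\eta_r$. For $|y|\ge r$ both $\psi$ and $-L\psi$ are averages of positive functions, by \eqref{e:sign}. So
\[
\psi(y)\ge C^{-\nu}|y|^{-n-\nu},\qquad -L\psi(y)\ge C^{-\nu}|y|^{-n-\nu-2s}\qquad\text{for }|y|\ge r.
\]
Since $(C\nu)^i/i!\le e^{C\nu}$, formula \eqref{e:fp} with $N=2j$ gives $\|h_\nu*\eta\|_{C^2(\R^n)}\le C^\nu$. By scaling, $|\psi|\le C^\nu r^{-n-\nu}$ and $|L\psi|\le C^\nu r^{-n-\nu-2s}$. The left hand side of \eqref{e:test} is therefore at least
\[
C^{-\nu}J_\nu(0,r)-C^\nu r^{-\nu}S(0,r).
\]
On the right hand side, $\int f\chi\psi$ is an average of $\langle h_\nu,(f\chi)(\cdot+z)\rangle$ over $|z|\le\frac12$. It is bounded by $A^\nu M_{2j+2}$, by \eqref{e:fp} and \eqref{e:loc}. Finally $\|(1-\chi)\psi\|_{C^2}\le C^\nu$, so the last term is at most $A^\nu$.
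\end{proof}

\begin{corollary}\label{c:doubling}
Let $x\in B_1$ and $\nu\in\EE$. Either $J_\nu(x)\le2\beta_\nu$ or $J_\nu(x)=\infty$. In the second case there are $r_0,c_0>0$ such that, for all $y\in B_{r_0}(x)$, $r\le r_0$ and $R\in[r,1]$,
\begin{equation}\label{e:doubling}
S(y,r)\ge c_0r^\nu,\qquad S(y,R)\le3C_1^\nu\,(R/r)^\nu S(y,r).
\end{equation}
\end{corollary}

\begin{proof}
If $J_\nu(x)>2\beta_\nu$, by continuity there is $r_0$ such that $J_\nu(y,r)>2\beta_\nu$ for $y\in B_{r_0}(x)$ and $r\le r_0$. Then \eqref{e:key} gives $2\beta_\nu<J_\nu(y,r)\le2C_1^\nu r^{-\nu}S(y,r)$, and \eqref{e:doubling} follows from \eqref{e:SJ}. The lower bound in \eqref{e:doubling} is incompatible with $J_\nu(x)<\infty$.
\end{proof}

Note that the doubling constant in \eqref{e:doubling} does not depend on the solution.

\subsection{Absence of points of infinite order}

\begin{proposition}\label{p:finite}
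If $0\in\FB$, then $J_\nu(0)=\infty$ for some $\nu\in\EE$.
\end{proposition}

\begin{proof}
Otherwise $J_\nu(0)\le2\beta_\nu$ for all $\nu\in\EE$. We show that $\theta(R):=\int_{B_R}(w+\mu)$ vanishes for some $R>0$, which contradicts $0\in\FB$. In the analytic case this is immediate from $\theta(R)\le2R^\nu\beta_\nu=2(AR)^\nu$.

In general, fix an integer $b\ge3+\log(2^{n+3}C_1)$, and for large $i$ set
\[
\nu_i:=2b^i-s,\qquad k_i:=2b^i+2,\qquad t_i:=M_{k_i}^{1/k_i},\qquad r_i:=(200At_i)^{-1}.
\]
The sequence $M_k^{1/k}$ is nondecreasing, so \eqref{e:DC} and Cauchy condensation give $\sum r_i=\infty$. Call $i$ \emph{good} if $t_i\le2^{\nu_{i-1}}$. The other indices contribute a finite amount, so the sum over the good ones still diverges. For good $i$ and $\nu\in\{\nu_{i-1},\nu_i\}$ we have $\beta_\nu\le A^\nu t_i^{\nu+3}\le(8At_i)^\nu$, hence
\begin{equation}\label{e:good}
(2r_i)^\nu\beta_\nu\le e^{-2\nu}.
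\end{equation}

Let $R_i$ be the largest $R\le\frac12$ with $\theta(R)\le e^{-\nu_i}$. Clearly $R_{i-1}\ge R_i$. For good $i$ we have $R_i\ge r_i$, since $\theta(r_i)\le2r_i^{\nu_i}\beta_{\nu_i}$. We claim that
\begin{equation}\label{e:step}
R_{i-1}\ge\min\big\{\tfrac12,\ R_i+\tfrac12r_i\big\}\qquad\text{for all large good }i.
\end{equation}
Write $r=r_i$ and $\nu=\nu_{i-1}$, and note that $r^{-1}\le200A\,2^\nu$ and $\nu_i\ge b\nu$. If $|x|\le R_i-r$, then $S(x,r)\le r^{-n-2}e^{-\nu_i}$. By \eqref{e:SJ}, \eqref{e:key}, \eqref{e:good} and the choice of $b$,
\[
S(x,2r)\le2(2C_1)^\nu r^{-n-2}e^{-b\nu}+e^{-2\nu}\le 2(200A)^{n+2}e^{-3\nu}+e^{-2\nu}.
\]
At most $Cr^{-n}$ such balls $B_{2r}(x)$ cover $B_{R_i+r/2}$, and each of them carries mass at most $(2r)^nS(x,2r)$. So $\theta(R_i+\frac r2)\le e^{-\nu}$ for large $i$, which is \eqref{e:step}.

Since the sum of $r_i$ over the good indices diverges, \eqref{e:step} forces $R_i=\frac12$ for all large $i$. Hence $\theta(\frac12)=0$.
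\end{proof}

Whether $J_\nu(x)$ is finite does not depend on the localization. We can thus define on $\FB$
\[
\nu(x):=\min\{\nu\in\EE:\ J_\nu(x)=\infty\}<\infty .
\]

\section{Main estimates on the dimension}

\subsection{Points of bounded order}
We consider the rescalings
\[
w_{y,r}:=\frac{w(y+r\,\cdot)}{r^{2s}S(y,r)},\qquad\mu_{y,r}:=\frac{\mu(y+r\,\cdot)}{S(y,r)},\qquad\text{so that}\quad\int_{B_1}(w_{y,r}+\mu_{y,r})=1 .
\]

\begin{lemma}\label{l:compact}
Let $J_\nu(x)=\infty$ and $R\ge2$. Fix $\chi_R\in C_c^\infty(B_{4R})$ with $0\le\chi_R\le1$ and $\chi_R=1$ on $B_{3R}$. For $y$ near $x$ and $r$ small,
\begin{gather}
L(\chi_Rw_{y,r})=\mu_{y,r}+G+o(1)\quad\text{and}\quad|\nabla^kG|\le C^{k+1}k!\quad\forall\,k\qquad\text{in }B_{2R},\label{e:G}\\
\|w_{y,r}\|_{C^{1+s}(B_R)}+\|\mu_{y,r}\|_{C^\alpha(B_R)}\le C.\label{e:hol}
\end{gather}
Here $o(1)$ tends to $0$ in $C^3$ as $r\to0$, and $C=C(n,s,\Lambda,\nu,R)$.
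\end{lemma}

\begin{proof}
Let $k_0:=\nu+s\in\N$. In $B_{2R}$ we have
\[
L(\chi_Rw_{y,r})-\mu_{y,r}=\frac{\tilde f(y+r\,\cdot)}{S(y,r)}+K*\big((1-\chi_R)\,\mathbf 1_{B_{1/r}}\,w_{y,r}\big),
\]
where $\tilde f:=f+K*(w\mathbf 1_{\R^n\setminus B_1(y)})$ is smooth near $y$. Since $S(y,r)\ge c_0r^\nu$, the first term is a polynomial of degree less than $k_0$ plus $o(1)$. By \eqref{e:doubling}, $\int_{B_T}w_{y,r}\le CT^{n+2s+\nu}$ for $1\le T\le1/r$. So by \eqref{e:K} the derivatives of order $k\ge k_0$ of the second term are bounded by $C^{k+1}k!$.

This proves \eqref{e:G} up to a polynomial of degree less than $k_0$. The functions $\chi_Rw_{y,r}$ and $\mu_{y,r}$ are bounded in $L^1(B_{4R})$ by \eqref{e:doubling}. Testing the equation with finitely many fixed functions then bounds the polynomial too. Estimate \eqref{e:hol} follows from \eqref{e:reg}.
\end{proof}

\begin{proposition}\label{p:low}
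Let $\nu\in\EE$ and $\Gamma^\nu:=\{x\in\FB:\ \nu(x)\le\nu\}$.
\begin{itemize}
\item[(i)] $\FB$ is porous near each point of $\Gamma^\nu$, and $\dim_\cH\Gamma^\nu\le n-\gamma_\nu$ with $\gamma_\nu=\gamma_\nu(n,s,\Lambda)>0$.
\item[(ii)] For every $\eps>0$ there is $\delta=\delta(n,s,\Lambda,\nu,\eps)>0$ such that $\dim_\cH\Gamma^\nu\le n-1+\eps$ if $\|a-1\|_{L^\infty}\le\delta$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) By \eqref{e:hol} and the normalization, $w_{y,r}+\mu_{y,r}>0$ on a ball of radius $c=c(n,s,\Lambda,\nu)$ contained in $B_2$. Thus for all $y$ near $x\in\Gamma^\nu$ and all small $r$, the ball $B_{2r}(y)$ contains a ball of radius $cr$ which misses $\FB$. A set with this property has upper Minkowski dimension at most $n-\gamma(n,c)$.

(ii) Suppose the claim fails for kernels $a_i\to1$ in $\KK$, and let $d:=n-1+\eps$. The corresponding sets $\Gamma_i^\nu$ have positive $\cH^d$ measure. By the density theorem for Hausdorff content, there are $x_i\in\Gamma^\nu_i$ and arbitrarily small $r_i$ with $\cH^d_\infty(\Gamma_i^\nu\cap B_{r_i}(x_i))\ge c\,r_i^d$.

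Choose $r_i$ so small that Lemma~\ref{l:compact} applies with $R=2$ and $R=8$, with $o(1)$ less than $1/i$. Along a subsequence the rescalings converge uniformly in $B_8$ to nonnegative functions $w_\infty$ and $\mu_\infty$ with $w_\infty\mu_\infty=0$. The function $v:=\chi_2w_\infty$ satisfies $c(-\Delta)^sv=\mu_\infty+G$ in $B_4$, with $G$ analytic. By \eqref{e:doubling}, $v+\mu_\infty$ vanishes on no ball centred in $\overline B_1$. The upper semicontinuity of $\cH^d_\infty$ gives
\begin{equation}\label{e:big}
\cH^d_\infty\big(\{v=\mu_\infty=0\}\cap\overline B_1\big)>0 .
\end{equation}
Cut off $G$ outside $B_3$ and let $\varphi_\infty:=-E*G$, with $E$ the fundamental solution of the limit operator. Then $v+\varphi_\infty$ solves the fractional obstacle problem in $B_3$ with the analytic obstacle $\varphi_\infty$. By \cite[Section~2]{FS19} this reduces locally to a nontrivial solution of the thin obstacle problem with zero obstacle, whose nodal set is $\{v=\mu_\infty=0\}$. That set has dimension at most $n-1$ by Almgren's stratification \cite[Section~8]{FS18}. This contradicts \eqref{e:big}.
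\end{proof}

\subsection{Points of large order}
The constant $\gamma_\nu$ may degenerate as $\nu\to\infty$. For large $\nu$ we need a doubling estimate with constants independent of $\nu$. Given $\nu\in\EE$ and $D\ge2$, define on $B_1(x)$
\[
{\rm d}\lambda_x:=\big(\mu+\nu^{2s}|y-x|^{-2s}w\big)|y-x|^{-n-\nu}\d y,\qquad
N(x,r):=\lambda_x\big(\{r/D\le|y-x|\le Dr\}\big).
\]

\begin{lemma}\label{l:N}
There are $D$ and $C$, depending only on $n,s,\Lambda$, with this property. If $\nu\in\EE$ and $J_\nu(x)<\infty=J_{\nu+2}(x)$, then there is $r_1(x)>0$ such that, for all $r\le r_1(x)$ and $R<1/D$,
\begin{equation}\label{e:N}
N(x,r)>0,\qquad N(x,R)\le C\max\{1,(R/r)^2\}\,N(x,r).
\end{equation}
\end{lemma}

\begin{proof}
Translate $x$ to the origin. We glue $h_\nu$ and $h_{\nu+2}$ at the scale $r$ by means of the real distribution
\[
\psi:=\frac1{2\pi i}\int_{\Re z=1}\Theta(z)\,r^z\,h_{\nu+z}\d z,\qquad\Theta(z):=\frac{(z-s)^2e^{z^2}}{z(2-z)} .
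\]
In the strip of Lemma~\ref{l:Q} the only pole of $h_{\nu+z}$ and of $Q(\nu+z,\omega)$ is $z=s$, and $\Theta$ cancels it. Shifting the contour to either side we find
\begin{equation}\label{e:shift}
\begin{aligned}
\psi&=\frac{s^2}2\,h_\nu+\frac1{2\pi i}\int_{\Re z=-s/2}\Theta(z)r^zh_{\nu+z}\d z\\
&=\frac{(2-s)^2e^4}2\,r^2h_{\nu+2}+\frac1{2\pi i}\int_{\Re z=2+s/2}\Theta(z)r^zh_{\nu+z}\d z .
\end{aligned}
\end{equation}
We use the first formula for $|y|\le r$ and the second for $|y|\ge r$. The integrals have relative size $(|y|/r)^{s/2}$ and $(r/|y|)^{s/2}$ respectively, and by Lemma~\ref{l:Q} the same holds after applying $L$, uniformly in $\nu$. Set $\omega_r(y):=\min\{1,r^2/|y|^2\}$. Then for $y\ne0$
\[
|\psi|+\nu^{-2s}|y|^{2s}|L\psi|\le C\,\omega_r\,|y|^{-n-\nu}.
\]
Moreover, by \eqref{e:sign} for $\nu$ and $\nu+2$, we can fix $D$ so large that, outside the annulus $\{r/D\le|y|\le Dr\}$,
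\[
\min\big\{\psi,\ -\nu^{-2s}|y|^{2s}L\psi\big\}\ge c\,\omega_r\,|y|^{-n-\nu}.
\]

Insert $\psi*\eta_t$ in \eqref{e:test}, with $\eta_t$ a mollifier, and let $t\to0$. By the first formula in \eqref{e:shift}, the ball $B_{2t}$ contributes $O(t^{-\nu}S(0,2t))$ to the left hand side. This tends to $0$ because $J_\nu(0)<\infty$. For the same reason dominated convergence applies outside $B_{2t}$. By the second formula in \eqref{e:shift} and by \eqref{e:fp}, the right hand side is $O(r^2)$, with a constant depending on $\nu$ and the solution. Hence, for $r<1/D$,
\[
c\int\omega_r\d\lambda_0\le C\,N(0,r)+O(r^2).
\]
Now $r^{-2}\int\omega_r\d\lambda_0\ge J_{\nu+2}(0,r)\to\infty$ as $r\to0$, so the error can be absorbed for small $r$. We get $0<\int\omega_r\d\lambda_0\le CN(0,r)$, which implies \eqref{e:N}.
\end{proof}

\begin{proposition}\label{p:high}
There is $\nu_*=\nu_*(n,s,\Lambda)$ such that, for every $\nu\in\EE$ with $\nu\ge\nu_*$,
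\[
\dim_\cH\{x\in\FB:\ \nu(x)=\nu+2\}\le n-1+\frac C{\log\nu}.
\]
\end{proposition}

\begin{proof}
By countable stability it suffices to consider a subset $X\subset B_{1/2}$ of this set on which $r_1(x)$ is bounded below by a positive constant. Let $\tau:=\nu^{-1/3}$, and let $F$ be the intersection of $X$ with a ball of radius $\ell$. We claim that, if $\ell$ is small enough in terms of $X$ and $\nu$, the convex hull of $F$ contains no ball $B_{\tau\ell}(x_0)$ with $x_0\in F$.

Assume it does. Using a $\frac\tau4$-net of directions, choose at most $C\tau^{1-n}$ points $x_i\in F$ such that every unit vector $e$ satisfies $(x_i-x_0)\cdot e\ge\frac12\tau\ell$ for some $i$. Let $r:=8D\ell/\tau$ and let $\varrho:=|y-x_0|\in[r/D,Dr]$. For a suitable $i$,
\[
|y-x_i|^2\le\varrho^2-\varrho\tau\ell+4\ell^2\le\varrho^2-\tfrac12\varrho\tau\ell\le\varrho^2\Big(1-\frac{\tau^2}{16D^2}\Big),
\]
and also $|y-x_i|\ge\varrho/2$. At such a point $y$ the density of $\lambda_{x_0}$ is at most $e^{-c\tau^2\nu}$ times that of $\lambda_{x_i}$. By \eqref{e:N},
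\begin{equation}\label{e:simplex}
N(x_0,r)\le e^{-c\tau^2\nu}\sum_i\big(N(x_i,r)+N(x_i,r/2)\big)\le C\tau^{1-n}e^{-c\tau^2\nu}\max_iN(x_i,r).
\end{equation}
Next let $R:=\nu r$. On $\{R/D\le|y-x_i|\le DR\}$ we have $\big||y-x_0|-|y-x_i|\big|\le|y-x_i|/\nu$, so $\lambda_{x_i}\le C\lambda_{x_0}$ there. Using \eqref{e:N} at $x_i$ and at $x_0$,
\[
N(x_i,r)\le CN(x_i,2r)\le CN(x_i,R)\le C\big(N(x_0,R/2)+N(x_0,2R)\big)\le C\nu^2N(x_0,r).
\]
Together with \eqref{e:simplex} this gives $1\le C\nu^{n+2}e^{-c\nu^{1/3}}$, which is false for $\nu\ge\nu_*$. The claim is proved.

Thus $F$ lies within $\tau\ell$ of the boundary of a convex set of diameter at most $2\ell$. It is therefore covered by $C\tau^{1-n}$ balls of radius $\tau\ell$. Iterating, $\dim_\cH X\le n-1+\log C/\log(1/\tau)$.
\end{proof}

\section{Proof of the main results}\label{s:proof}

\subsection{Proof of Theorems~\ref{t:main} and \ref{t:sharp}}
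Item (i) of Theorem~\ref{t:main} follows from Proposition~\ref{p:finite} and Corollary~\ref{c:doubling}. Item (ii) then follows from Proposition~\ref{p:low}(i).

Given $\eps\in(0,\frac12]$, choose $\bar\nu\in\EE$ with $\bar\nu\ge\nu_*$ and $C/\log\bar\nu\le\eps$, where $C$ is the constant of Proposition~\ref{p:high}. Since $\nu(x)$ is always finite and $\EE$ is countable,
\[
\dim_\cH\big(\FB\setminus\Gamma^{\bar\nu}\big)\le n-1+\eps .
\]
Taking $\eps=\frac12$ and using Proposition~\ref{p:low}(i) gives Theorem~\ref{t:main}(iii). Using Proposition~\ref{p:low}(ii) instead gives Theorem~\ref{t:sharp}(ii). Finally, $S(x,r)=O(r^\kappa)$ implies $\nu(x)\ge\kappa$ by \eqref{e:doubling}. So Theorem~\ref{t:sharp}(i) follows from Proposition~\ref{p:high} for large $\kappa$, and it is trivial for bounded $\kappa$ after enlarging $C$.\qed

\subsection{Proof of Corollary~\ref{c:iso}}
Let $x_0\in\FB$, $\nu=\nu(x_0)$ and $k>\nu+2s$. We use the function $u_{x_0}$ on $\R^{n+1}$ and the height $H_{u_{x_0}}$ of \cite[Section~3]{FS19}. The trace of $u_{x_0}$ is $w$, its flux is a multiple of $\mu$, and away from $\R^n$ it solves the extension equation with right hand side $O(|x_{n+1}|^{1-2s}|x-x_0|^{k-1})$. Up to this error $|u_{x_0}|$ is a subsolution. Local boundedness, and a test function to estimate $\mu$, give
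\[
r^{2s}S(x_0,r/4)\le C\big(r^{-(n+1-2s)}H_{u_{x_0}}(r)\big)^{1/2}+Cr^{k+1}.
\]
By Theorem~\ref{t:main}(i) the left hand side is at least $cr^{\nu+2s}$. Hence $x_0$ belongs to the set $\Gamma_{\varphi,\theta}(u)$ of \cite{FS19}, for this $k$ and $\theta=\frac12$. By \cite[Theorem~1.2]{FS19} each of these countably many sets is $(n-1)$-rectifiable and satisfies the stated classification.\qed

\section{Non-homogeneous blow-ups}

We now prove Theorem~\ref{t:example}. The set $\{w>0\}$ will consist of generations of six small spots. Through a fine angular pattern in the kernel, each generation creates six wells in $\mu$ at the next scale, and the next generation forms in these wells.

Fix an even integer $k\ge h+30$. Constants may depend on $k$ but not on $\rho$, which is taken small.

\medskip\noindent\textbf{1. The kernel.}
Let $b_1=e_1,b_2,\dots,b_6$ be the vertices of a regular hexagon on the unit circle, $\mathcal G$ its symmetry group, and $\tau:=\sqrt3/2$. Choose a smooth even function $\sigma\ge0$ which vanishes only at $0$ and $\pm\tau$, with $\sigma=t^{k+2}$ near $0$, $\sigma''(\tau)>0$, and $\sigma=1$ for $|t|\ge2$. Let $\sigma_1,\sigma_2$ be smooth, even, supported in $\{\frac12<|t|<2\}$, and equal near $\pm\tau$ to $1$ and $|t|-\tau$ respectively. For $\delta\in\R^2$ with $|\delta|\le1$ set
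\[
\sigma_\delta:=\sigma+\delta_1\sigma_1+\delta_2\sigma_2,\qquad\Phi_\delta(x):=\sum_{i=1}^6\sigma_\delta(x\cdot b_i^\perp).
\]
The function $\Phi_0\ge0$ vanishes only at $0$ and at the $b_i$, and the $b_i$ are nondegenerate minima. Fix $c_1<\frac1{10}$ such that $\Phi_0$ is uniformly convex on each disc of $\mathcal U:=\bigcup_iB_{c_1}(b_i)$. Note that
\begin{equation}\label{e:tune}
\big(\Phi_\delta(b_1),\,\partial_1\Phi_\delta(b_1)\big)=(4\delta_1,\,4\tau\delta_2).
\end{equation}
Define
\[
z_\delta(\vartheta):=\sigma_\delta\big(\rho^{-1}\dist(\vartheta,\tfrac\pi3\mathbb Z)\big),\qquad Z_\delta(x):=z_\delta(\arg x)\,|x|^{-2-2s}.
\]
Let $\tilde z_\delta$ be a $\mathcal G$-invariant trigonometric polynomial, affine in $\delta$, with $\|\tilde z_\delta-z_\delta\|_{C^{k+4}}\le1$. We use the kernels given by
\[
a:=1-\lambda\tilde z_\delta,\qquad0<\lambda\le\rho^{k-24}.
\]
For small $\rho$ they satisfy $\|a-1\|_{C^{h+2}}\le\min\{\eps,\frac12\}$. Moreover $K=K'-\lambda Z_\delta$, where the angular part of $K'$ is bounded in $C^{k+4}$.

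\medskip\noindent\textbf{2. The effect of the other generations.}
Let $\mathcal W$ be the closed convex set of all $\mathcal G$-invariant functions $W\in L^1(\R^2)$, $W\ge0$, supported in $\bigcup_i\overline B_{\rho^3}(b_i)$, with $m:=\frac16\int W\in[\rho^{25},\rho^{15}]$. Given $W\in\mathcal W$ we take $\lambda:=\rho^{k+1}/m$. Away from the support of $W$,
\[
G:=LW=G'+\rho^{k+1}P(\cdot/\rho),\qquad G':=-K'*W,\qquad P(x):=m^{-1}(Z_\delta*W)(\rho x).
\]
Let $\T$ denote the Taylor polynomial of degree $k$ at $0$, and $H:=G-\T G$. Since $G$ is even, $H=O(|x|^{k+2})$ at the origin.

For $|y-b_i|\le\rho^3$ we have $Z_\delta(\rho x-y)=\sigma_\delta(x\cdot b_i^\perp)+O(\rho)$ in $C^{k+2}(B_{10})$. As a function of $x$, $Z_\delta(\rho x-y)$ vanishes to order $k+2$ at the point $(y-b_i)/\rho\in\overline B_{\rho^2}$. Consequently, for some fixed $c_0\le\frac1{10}$,
\begin{gather}
P=\Phi_\delta+O(\rho)\ \text{ in }C^{k+2}(B_{10}),\qquad|\T P(x)|\le C\rho^4(1+|x|)^k,\label{e:P1}\\
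c|x|^{k+2}\le P-\T P\le C|x|^{k+2}\quad\text{in }B_{c_0}.\label{e:P2}
\end{gather}
Since $m\le\rho^{15}$, we also have
\begin{equation}\label{e:P3}
|G'-\T G'|\le Cm|x|^{k+2}\quad\text{in }B_{c_0},\qquad|\T G(x)|\le C\rho^5(1+|x|)^k .
\end{equation}
Let $\mathcal A:=\{c_0\le|x|\le c_0/\rho\}$. If $|\delta|\le C\rho$, then
\begin{equation}\label{e:P4}
P\ge c\quad\text{on }\mathcal A\setminus\mathcal U .
\end{equation}
In $B_{10}$ this follows from \eqref{e:P1}. For $|x|\ge10$ some $i$ has $|x\cdot b_i^\perp|\ge5$, so that $z_\delta(\arg(\rho x-y))=1$ for $y$ near $b_i$, while $z_\delta\ge-C\rho$ everywhere.

On $\mathcal A$ we define
\[
V(x):=-\T G(x)+\sum_{j\in\mathbb Z\setminus\{0\}}\rho^{j(k+1)}H(\rho^{-j}x).
\]
By \eqref{e:P2} and \eqref{e:P3} its terms are estimated as follows.
\begin{itemize}
\item[(a)] For $j\le-1$ the contributions of $G'$ add up to $O(m\rho|x|^{k+2})$.
\item[(b)] The contribution of $P$ for $j=-1$ is $P-\T P$.
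\item[(c)] The contributions of $P$ for $j\le-2$ add up to a quantity between $c\rho|x|^{k+2}$ and $C\rho|x|^{k+2}$.
\item[(d)] The terms with $j\ge1$, together with $\T G$, are $O(\rho^5|x|^k)$.
\end{itemize}
On $\mathcal U$ the upper bounds also hold for two derivatives. Hence
\begin{equation}\label{e:V}
V=\Phi_\delta+O(\rho)\quad\text{in }C^2(\mathcal U),\quad\text{uniformly for }|\delta|\le1 .
\end{equation}
The function $V$ is affine in $\delta$. By \eqref{e:tune} and \eqref{e:V} there is a unique $\delta=\delta(W)$ such that
\[
V(b_1)=-\rho^8,\qquad\partial_1V(b_1)=0 .
\]
It satisfies $|\delta|\le C\rho$ and depends continuously on $W\in L^1$. With this choice, symmetry and \eqref{e:V} give
\begin{equation}\label{e:well}
c|x-b_i|^2\le V+\rho^8\le C|x-b_i|^2\quad\text{in }B_{c_1}(b_i).
\end{equation}
On $\mathcal A\setminus\mathcal U$ we have $|G|\le Cm$. So (a)--(d), \eqref{e:P1} and \eqref{e:P4} yield
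\begin{equation}\label{e:pos}
V+G\ge c+c\rho|x|^{k+2}-C\rho^4|x|^k-Cm\rho|x|^{k+2}>0\quad\text{on }\mathcal A\setminus\mathcal U .
\end{equation}

\medskip\noindent\textbf{3. A fixed point.}
Let $W'$ be the minimizer of $\frac12\langle Lv,v\rangle+\int Vv$ among all $v\in H^s(\R^2)$ with $v\ge0$ and $v=0$ outside $\mathcal U$. It is unique, hence $\mathcal G$-invariant. We check that $W'\in\mathcal W$.

Let $\eta\in C_c^\infty(B_1)$ satisfy $0\le\eta\le1$ and $\eta=1$ on $B_{1/2}$. Then $L\eta\ge c$ on $B_{1/2}$ and $|L\eta|\le C(1+|x|)^{-2-2s}$. Set
\[
\bar v:=C_2\,\rho^8\ell^{2s}\sum_i\eta\big((\cdot-b_i)/\ell\big),\qquad\ell:=C_3\rho^4 .
\]
For $C_2$ large, $L\bar v\ge\rho^8\ge-V$ on the discs $B_{\ell/2}(b_i)$. On the rest of $\mathcal U$ we have $L\bar v\ge-CC_2\rho^8\ge-V$ by \eqref{e:well}, if $C_3$ is large. So $W'\le\bar v$ by comparison. This gives the condition on the support, and $\int W'\le C\rho^{16+8s}$.

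A small multiple of $\rho^8\ell^{2s}\eta((\cdot-b_1)/\ell)$, now with $\ell=c\rho^4$, has energy at most $-c\rho^{24+8s}$. The energy of $W'$ is at least $-\rho^8\int W'$. Thus $\int W'\ge c\rho^{16+8s}$, and $W'\in\mathcal W$ for small $\rho$.

The map $W\mapsto W'$ is continuous in $L^1$, by strict convexity. Its image is bounded in $H^s$, hence precompact. By Schauder's theorem it has a fixed point $W$. This fixes $\lambda$, $\delta$ and the kernel, and $\min\{LW+V,W\}=0$ in $\mathcal U$. In particular $W\in C^{1+s}$.

\medskip\noindent\textbf{4. Conclusion.}
Let $\kappa:=k+1+2s$. With $G=LW$ now defined on all of $\R^2$, set
\[
w(x):=\sum_{j\ge0}\rho^{j\kappa}W(\rho^{-j}x),\qquad\mu(x):=\sum_{j\in\mathbb Z}\rho^{j(k+1)}H(\rho^{-j}x).
\]
On $\mathcal A$ we have $\mu=LW+V$. By Step 3 and \eqref{e:pos}, $\mu\ge0$ there and $\mu=0$ on $\{W>0\}$. Since $\mu(\rho x)=\rho^{k+1}\mu(x)$, it follows that $\mu\ge0$ and $w\mu=0$ on $\R^2$. Moreover
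\[
Lw-\mu=\sum_{j\ge0}\rho^{j(k+1)}\,\T G(\rho^{-j}x)-\sum_{j<0}\rho^{j(k+1)}H(\rho^{-j}x).
\]
The first sum is a polynomial of degree at most $k$. The second converges in a complex neighbourhood of $\overline B_2$, because $H$ is holomorphic near $\overline B_{1/2}$ and vanishes to order $k+2$ at $0$. So $Lw-\mu$ is analytic in $B_2$.

Take $\chi\in C_c^\infty(B_2)$ with $\chi\ge0$ and $\chi=1$ on $B_{3/2}$, and define
\[
u:=E*(\chi\mu),\qquad\varphi:=u-w=E*(\chi\mu-Lw).
\]
Then $u$ solves \eqref{e:ob} in $\R^2$. The function $\chi\mu-Lw$ is smooth, integrable, and analytic in $B_{3/2}$, and this ball contains the support of $w$. This proves (i). Item (ii) holds by construction.

Finally, let $w_\infty(x):=\sum_{j\in\mathbb Z}\rho^{j\kappa}W(\rho^{-j}x)$. Up to normalization, the blow-ups of $w$ at $0$ are the functions $w_\infty(t\,\cdot)$ with $t\in(\rho,1]$. Their supports are pairwise distinct and none of them is a cone. This proves (iii).\qed

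\begin{thebibliography}{99}
\bibitem{AR} N.~Abatangelo, X.~Ros-Oton, Obstacle problems for integro-differential operators: higher regularity of free boundaries, \emph{Adv. Math.} 360 (2020).
\bibitem{Bang} T.~Bang, The theory of metric spaces applied to infinitely differentiable functions, \emph{Math. Scand.} 1 (1953).
\bibitem{BFR} B.~Barrios, A.~Figalli, X.~Ros-Oton, Global regularity for the free boundary in the obstacle problem for the fractional Laplacian, \emph{Amer. J. Math.} 140 (2018).
\bibitem{CRS} L.~Caffarelli, X.~Ros-Oton, J.~Serra, Obstacle problems for integro-differential operators: regularity of solutions and free boundaries, \emph{Invent. Math.} 208 (2017).
\bibitem{CSS} L.~Caffarelli, S.~Salsa, L.~Silvestre, Regularity estimates for the solution and the free boundary of the obstacle problem for the fractional Laplacian, \emph{Invent. Math.} 171 (2008).
\bibitem{CS} L.~Caffarelli, L.~Silvestre, An extension problem related to the fractional Laplacian, \emph{Comm. Partial Differential Equations} 32 (2007).
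\bibitem{CGR} G.~Covi, M.~\'A.~Garc\'ia-Ferrero, A.~R\"uland, On the Calder\'on problem for nonlocal Schr\"odinger equations with homogeneous, directionally antilocal principal symbols, arXiv:2109.14976.
\bibitem{F26} X.~Fern\'andez-Real, Existence of odd-frequency free boundary points in the Signorini problem, arXiv:2611.34456.
\bibitem{FR21} X.~Fern\'andez-Real, X.~Ros-Oton, Free boundary regularity for almost every solution to the Signorini problem, \emph{Arch. Ration. Mech. Anal.} 240 (2021).
\bibitem{FRbook} X.~Fern\'andez-Real, X.~Ros-Oton, \emph{Integro-Differential Elliptic Equations}, Birkh\"auser, 2024.
\bibitem{FRS} A.~Figalli, X.~Ros-Oton, J.~Serra, Regularity theory for nonlocal obstacle problems with critical and subcritical scaling, preprint (2023).
\bibitem{FS18} M.~Focardi, E.~Spadaro, On the measure and the structure of the free boundary of the lower dimensional obstacle problem, \emph{Arch. Ration. Mech. Anal.} 230 (2018).
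\bibitem{FS19} M.~Focardi, E.~Spadaro, The local structure of the free boundary in the fractional obstacle problem, arXiv preprint (2019).
\bibitem{FrSa} F.~Franceschini, O.~Savin, Solutions to the thin obstacle problem and the 2D frequency, preprint.
\bibitem{FrSe} F.~Franceschini, J.~Serra, Free boundary partial regularity in the thin obstacle problem, arXiv:2112.11104.
\bibitem{GR} N.~Garofalo, X.~Ros-Oton, Structure and regularity of the singular set in the obstacle problem for the fractional Laplacian, \emph{Rev. Mat. Iberoam.} 35 (2019).
\bibitem{Hor} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.
\bibitem{Liess} O.~Liess, Antilocality of complex powers of elliptic differential operators with analytic coefficients, \emph{Ann. Scuola Norm. Sup. Pisa} 9 (1982).
\bibitem{Log} A.~Logunov, Nodal sets of Laplace eigenfunctions: polynomial upper estimates of the Hausdorff measure, \emph{Ann. of Math.} 187 (2018).
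\bibitem{RTW} X.~Ros-Oton, C.~Torres-Latorre, M.~Weidner, Semiconvexity estimates for nonlinear integro-differential equations, \emph{Comm. Pure Appl. Math.} 78 (2025).
\end{thebibliography}

\end{document}
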